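\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\dd}{\,\mathrm{d}}
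\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The fifth moment of Eisenstein series]{The Gaussian moments conjecture for the fifth moment of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gaussian moments, fifth moment, Eisenstein series, Hecke--Maass cusp form, random wave conjecture, joinings.}
\subjclass[2020]{11F12, 11F72, 37A30, 58J51}

\begin{abstract}
We prove the Gaussian moments conjecture for Eisenstein series on the modular surface for every $n\leq 5$. The result is unconditional, allows any compactly supported test function, and involves no average over the spectral parameter. For Hecke--Maass cusp forms we obtain the same result under the generalized Lindel\"of hypothesis. The proof combines an $L^{5+\delta}$ bound of the conjectured order of magnitude with a rigidity theorem for ergodic solutions of the Helmholtz equation in the plane.
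\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Berry's random wave model predicts that a high energy eigenfunction on a chaotic surface takes Gaussian values. Hejhal and Rackner \cite{HR} tested this on the modular surface $\X=\mathrm{SL}_2(\mathbb Z)\backslash\mathbb H$, with measure $\dd\mu=y^{-2}\dd x\dd y$, both for cusp forms and for Eisenstein series. Let $\phi$ be a real Hecke--Maass cusp form with $\|\phi\|_2=1$ and spectral parameter $t$. Let $E_t(z)=E(z,1/2+it)$ and $e^{i\theta(t)}=\xi(1+2it)/|\xi(1+2it)|$, where $\xi$ is the completed zeta function. We write $f$ for either of the real functions
\begin{equation}\label{eq:f}
f=\sqrt{\frac{\pi}{3}}\,\phi\qquad\text{or}\qquad f=\sqrt{\frac{\pi}{6\log t}}\,e^{i\theta(t)}E_t .
\end{equation}
In this normalization the Gaussian moments conjectures, as formulated by Huang and Li \cite{HL}, read as follows.

\begin{conjecture}\label{c1}
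Let $f$ be the cusp form in \eqref{eq:f}. For every $n\geq1$ and $\psi\in C_c^\infty(\X)$,
\begin{equation}\label{eq:conj}
\lim_{t\to\infty}\int_\X\psi f^n\dd\mu=\frac1{\sqrt{2\pi}}\int_\R u^ne^{-u^2/2}\dd u\int_\X\psi\dd\mu .
\end{equation}
\end{conjecture}

\begin{conjecture}\label{c2}
The formula \eqref{eq:conj} also holds for the Eisenstein series in \eqref{eq:f}.
\end{conjecture}

The case $n=2$ is quantum unique ergodicity, due to Lindenstrauss \cite{Lin} and Soundararajan \cite{Sou} for cusp forms and to Luo and Sarnak \cite{LS} for Eisenstein series. The case $n=3$ was settled by Huang \cite{Hua} and Guo \cite{Guo}, after Watson \cite{Wat} had treated cusp forms with $\psi\equiv1$. Huang and Li \cite{HL} bounded the variance of cubic moments, and Wang and Zhang \cite{WZ} proved their decay without arithmetic. For $n=4$, after work of Buttcane and Khan \cite{BK} and Ki \cite{Ki}, Zhu \cite{Zhu} has recently proved Conjecture \ref{c1}. For Eisenstein series, Humphries \cite{Hum} obtained the sharp $L^4$ bound, and Djankovi\'c and Khan \cite{DK20,DK24} evaluated the regularized and truncated fourth moments. We know of no result in the literature on either conjecture for any $n\geq5$, even under the generalized Lindel\"of hypothesis (GLH).

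There are two obstacles at $n=5$. Parseval's identity turns the fourth moment into a mean value of $L$-functions, and no comparable formula is available for the fifth. Large values also matter, since a single peak of height $t^{2/5}$ already contributes a constant to $\int|f|^5$.

\subsection{The fifth moment}
Our main result is the following.

\begin{theorem}\label{thm:Eis}
Conjecture \ref{c2} holds for all $n\leq5$. More generally, there is an absolute constant $\delta>0$ such that, for the Eisenstein series $f$ in \eqref{eq:f}, any $\psi\in C_c(\X)$ and any continuous function $\Phi(u)\ll1+|u|^{5+\delta}$,
\[
\lim_{t\to\infty}\int_\X\psi\,\Phi(f)\dd\mu=\frac1{\sqrt{2\pi}}\int_\R\Phi(u)e^{-u^2/2}\dd u\int_\X\psi\dd\mu .
\]
\end{theorem}

\begin{theorem}\label{thm:cusp}
Assume GLH. Then the same formula holds for Hecke--Maass cusp forms. In particular, Conjecture \ref{c1} holds for all $n\leq5$.
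\end{theorem}

Our method gives no rate of convergence, and it does not reach $n=6$. The large values are controlled by the next theorem.

\begin{theorem}\label{thm:Lp}
There is an absolute constant $p>5$ such that, for every compact $D\subset\X$ and $t\geq2$,
\[
\|E_t\|_{L^p(D)}\ll_D\sqrt{\log t}.
\]
Under GLH we also have $\|\phi\|_{L^p(D)}\ll_D1$.
\end{theorem}

It is essential that there is no loss here, not even a logarithm, because the bound is used for uniform integrability. Following the high/low method of Guth, Maldague and Wang \cite{GMW}, we show that values of $f$ larger than $\sqrt r$ force excess mass on discs of radius $r/t$. For $r\geq t^{\eps}$, the variance of this mass is bounded by the fourth moment estimate of Jutila and Motohashi \cite{JM}. For smaller $r$ we use the distribution of the directions of $f$, which we compute from an exact identity between squares of raised forms. Together with Blomer's bound $E_t\ll t^{1/3+\eps}$ \cite{Blo}, this would give every $p<5$. One further step of van der Corput's method takes us past $5$.

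\subsection{Ergodic solutions of the Helmholtz equation}
Around a random point, at the scale of one wavelength, $f$ converges along subsequences to a stationary random solution of $\Delta u+u=0$ on $\R^2$. This point of view is due to Bourgain \cite{Bou}, Abert, Bergeron and Le Masson \cite{ABM}, and Ingremeau \cite{Ing}. The following theorem takes the place of a formula for the fifth moment.

\begin{theorem}\label{thm:rigid}
Let $u$ be a real, stationary, ergodic, square-integrable random field on $\R^2$ whose spectral measure is absolutely continuous with respect to arc length on the unit circle. Then $u$ is Gaussian.
\end{theorem}

The closest earlier results that we know are the theorem of Foia\c s and Str\u atil\u a \cite{FS} on spectral measures carried by Kronecker sets, and that of Backhausz and Szegedy \cite{BS} on random regular graphs. The statement is false for the parabola, where limits of theta sums \cite{Mar} give counterexamples.

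Suppose that Theorem \ref{thm:rigid} fails, and take a field that is as far from Gaussian as possible. By the $L^4$ orthogonality of Fefferman and C\'ordoba \cite{Cor}, its second variation is a compact perturbation of a negative scalar. We deduce that the self-joinings near the diagonal are graphs, as for the simple systems of del Junco and Rudolph \cite{dJR}, and come from a Lie group. In the spirit of Ratner \cite{Rat}, we then study how two close samples drift apart. An algebraic argument shows that they do so only by linear changes of variables which act on the plane as rotations. This leaves too few different samples, and we obtain a contradiction.

\subsection{Structure of the paper and notations}
The arithmetic estimates are in \S\ref{sec:arith}. In \S\ref{sec:moments} we prove Theorem \ref{thm:Lp}, and we deduce Theorems \ref{thm:Eis} and \ref{thm:cusp} from Theorem \ref{thm:rigid}. After the preparations in \S\ref{sec:prelim}, we prove Theorem \ref{thm:rigid} in \S\ref{sec:rigid}. The last two sections use no arithmetic.

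The letter $\eps$ denotes a small positive number, which may change from line to line. We write $x_+=\max(x,0)$, and $\mathbf m$ for the uniform probability measure on the unit circle. The letter $D$ denotes a fixed compact subset of $\X$ or of its unit tangent bundle, and $D'$ a compact neighbourhood of it. Implied constants may depend on $\eps$ and $D$. In \S\S\ref{sec:arith}--\ref{sec:moments} we treat both functions \eqref{eq:f} together, assuming GLH for cusp forms. We put $\kappa=1/3$ for Eisenstein series and $\kappa=9/20$ for cusp forms.

\section{Spectral and pointwise bounds}\label{sec:arith}

\subsection{Squares of raised forms}
We view $f$ as a function on the unit tangent bundle $\Gamma\backslash G$, where $G=\mathrm{PSL}_2(\R)$ and $\Gamma=\mathrm{PSL}_2(\mathbb Z)$. Let $X_1,X_2$ be the two unit horizontal vector fields. For $x\in\R^2$ put $g\cdot x=g\exp((x_1X_1+x_2X_2)/t)$. Fix a radial bump function $w\geq0$ of integral $1$ which is positive on the closed unit disc, and set
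\[
\A_N\varphi(g)=N^{-2}\int_{\R^2}w(x/N)\varphi(g\cdot x)\dd x .
\]
Let $\mathsf R=X_1+iX_2$ and $\mathsf L=X_1-iX_2$. If $v$ has weight $2m$ in a unitary representation with Casimir eigenvalue $1/4+\tau^2$, then
\begin{equation}\label{eq:RL}
\|\mathsf Rv\|^2=\big((m+\tfrac12)^2+\tau^2\big)\|v\|^2,\qquad \|\mathsf Lv\|^2=\big((m-\tfrac12)^2+\tau^2\big)\|v\|^2 .
\end{equation}
Put $c_n=|n+\frac12+it|$, and define $f_n$ by $f_0=f$, $\mathsf Rf_n=c_nf_{n+1}$ and $\mathsf Lf_{n+1}=-c_nf_n$. Then $f_{-n}=(-1)^n\overline{f_n}$, and
\begin{equation}\label{eq:ladder}
\mathsf R(f_n^2)=2c_nf_nf_{n+1}=-\mathsf L(f_{n+1}^2).
\end{equation}

For $n\geq0$ we write $f_n^2=M_n+O_n+q_n$, with $q_n\in L^2(\Gamma\backslash G)$ of mean zero. For cusp forms, $M_0=1$ and all other $M_n,O_n$ vanish. For Eisenstein series, the square of the constant term of $f_n$ is a combination of $y$ and $y^{1\pm2it}$. We let $O_n$ be the matching combination of Eisenstein series of weight $4n$ at $s=1\pm2it$. For $n\geq1$ we put
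\[
M_n(g)=\frac{\pi}{3\log t}E_{4n}(g,1),\qquad E_{4n}(g,s)=\sum_v|v|^{-2s}(v/\bar v)^{2n}.
\]
Here $v$ runs over the primitive vectors, up to sign, of the unimodular lattice in $\CC$ attached to $g$. For $M_0$ we use the constant term of the Laurent expansion at $s=1$, and add the constant that gives $q_0$ mean zero. The Maass--Selberg relation gives $M_0=1+o(1)$ on $D$; see \cite{Hum}. The functions $M_n+O_n$ satisfy the outer identity in \eqref{eq:ladder}, since their leading terms do. Hence $\mathsf Rq_n=-\mathsf Lq_{n+1}$.

\begin{lemma}\label{lem:spec}
There is $\delta_0>0$ such that, for $t^\eps\leq N\leq t^\kappa$ and $0\leq n\leq N^{1/10}$,
\[
\|\A_N(f_n^2)-M_n\|_{L^2(D)}^2\ll t^\eps\big(N^{-1}+n^3t^{-2\delta_0}\big).
\]
\end{lemma}

\begin{proof}
We integrate by parts repeatedly with the Casimir operator. This shows that $O_n$, and the part of $q_n$ with spectral parameter larger than $t^{1+\eps}/N$, contribute negligibly. Also $\A_NM_n=M_n+O((1+n)^2N/t)$. It remains to bound the $L^2$ norm of the rest of $q_n$.

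First let $n=0$, and let $f$ be an Eisenstein series. The triple product formulas \cite[\S4.1]{HL} and Stirling's formula give, for $t_j,|\nu|\leq t$,
\begin{align*}
|\langle q_0,\phi_j\rangle|^2&\ll \frac{t^\eps}{t\,t_j}\,|L(\tfrac12,\phi_j)L(\tfrac12+2it,\phi_j)|^2,\\
|\langle q_0,E_\nu\rangle|^2&\ll \frac{t^\eps}{t(1+|\nu|)}\,|\zeta(\tfrac12+i\nu)|^4\prod_\pm|\zeta(\tfrac12+2it\pm i\nu)|^2 .
\end{align*}
Jutila and Motohashi \cite[Theorem 2]{JM} proved that, for $K\geq1$ and $T\geq0$,
\[
\sum_{K\leq t_j\leq2K}|L(\tfrac12+iT,\phi_j)|^4\ll(K^2+T^{4/3})^{1+\eps}.
\]
By Cauchy--Schwarz, the forms with $t_j\asymp K$ contribute $O(t^\eps(K/t+t^{-1/3}))$. By the Weyl bound and the fourth moment of $\zeta$, the continuous spectrum contributes $O(t^{-1/3+\eps})$. The total is $O(t^\eps/N)$. For cusp forms, Watson's formula \cite{Wat} and Rankin--Selberg unfolding have the same archimedean factors, so GLH gives the same total.

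Now let $q_{n,\pi}$ be the component of $q_n$ in an irreducible representation $\pi$. By \eqref{eq:RL},
\[
\big((2n+\tfrac32)^2+\tau^2\big)\|q_{n+1,\pi}\|^2=\big((2n+\tfrac12)^2+\tau^2\big)\|q_{n,\pi}\|^2 .
\]
Thus $\|q_{n+1,\pi}\|\leq\|q_{n,\pi}\|$, unless $\pi$ has lowest weight $4n+4$. So we only have to bound $\langle f_m^2,F\rangle$, for $m\leq n$ and $F$ an $L^2$-normalized holomorphic Hecke cusp form of weight $k=4m$.

Since $\langle\mathsf R(f_af_b),F\rangle=0$, we have $|\langle f_m^2,F\rangle|\asymp|\langle f_{2m}f,F\rangle|$. In the Eisenstein case we unfold $f_{2m}$, as in \cite{Jak}, and use
\[
\int_0^\infty y^{s-1}e^{-y}K_{it}(y)\dd y=\frac{\sqrt\pi\,\Gamma(s+it)\Gamma(s-it)}{2^s\,\Gamma(s+\frac12)}
\]
at $s=k/2+it$. Stirling's formula gives
\[
\langle f_m^2,F\rangle\ll t^{-1/2+\eps}k^{-1/4}|L(\tfrac12,F)L(\tfrac12+2it,F)|\ll k^{1/4}t^{-\delta_0+\eps}.
\]
The last step uses the uniform subconvex bound $L(\frac12+iT,F)\ll(k+|T|)^{1/2-\delta_0}$ of \cite{MV}. In the cuspidal case the Watson--Ichino formula has the same archimedean factor \cite{BHMWW}, and we apply GLH. Summing over $F$ and $m$ completes the proof.
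\end{proof}

\subsection{The sup-norm}

\begin{lemma}\label{lem:sup}
There is $\delta_1>0$ such that $\|f\|_{L^\infty(D)}\ll t^{\kappa-\delta_1}$.
\end{lemma}

\begin{proof}
For cusp forms this follows from the bound $t^{5/12+\eps}$ of Iwaniec and Sarnak \cite{IS}. For Eisenstein series we use the approximate functional equation of the Epstein zeta function, as in \cite{Blo}. It suffices to prove, for some $\delta>0$, that
\[
S=\sum_{v\in\Lambda}W(v/N)|v|^{2iT}\ll Nt^{1/3-\delta/2}.
\]
Here $N\leq t^{1/2+\eps}$, $T\asymp t$, the lattice $\Lambda\subset\CC$ lies in a compact family, and $W$ is smooth and supported on $|v|\asymp1$. By the trivial bound we may assume $N\geq t^{1/3-\delta}$.

We need the following estimate. Let $\varphi$ be holomorphic and bounded near the support of $W$, with $|\varphi^{(k)}|\asymp1$ there for $2\leq k\leq6$. Then, for an absolute $\delta_2>0$,
\begin{equation}\label{eq:vdc}
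\sum_{v\in\Lambda}W(v/U)e^{iZ\Re\varphi(v/U)}\ll U^{2-\delta_2}\qquad(U^{3/2}\leq Z\leq U^5).
\end{equation}
Indeed, choose $k$ with $U^{-3/2}\leq ZU^{-k}\leq U^{-1/2}$. After a partition of unity, the $k$-th derivative of $\Re\varphi$ along some lattice vector of bounded length has size $\asymp1$. We apply van der Corput's $k$-th derivative test \cite[Theorem 5.13]{Tit} on each line in that direction.

Weyl differencing with $B=Nt^{-1/3+\delta}$ gives
\[
|S|^2\ll\frac{N^4}{B^2}+N^2\max_{0<|h|\ll B}|S_h|,\qquad S_h=\sum_{v\in\Lambda}W_h(v/N)\,|1+h/v|^{2iT},
\]
with $h\in\Lambda$ and uniformly smooth $W_h$. The phase of $S_h$ is $Z\Re\varphi(v/N)$, where $Z=2T|h|/N\ll t^{2/3+\delta}$ and $\varphi(v)=h/(|h|v)+o(1)$ is holomorphic. Its Hessian is therefore nondegenerate.

By Poisson summation and stationary phase, $S_h$ equals, up to a negligible error, $N^2/Z$ times a smoothly weighted sum over the dual vectors $u$ with $|u|\asymp U=Z/N$. The new phase is $Z\Re\varphi^*(\bar u/U)$, where $\varphi^*$ is a branch of the Legendre transform of $\varphi$. Thus $\varphi^*(u)=c\sqrt u+o(1)$ is holomorphic, with $|c|\asymp1$. Trivially $S_h\ll Z$. If $Z\geq t^{2/3-\delta}$, then $t^{1/7}\leq U\ll t^{1/3+2\delta}$, so \eqref{eq:vdc} applies and gives $S_h\ll ZU^{-\delta_2}$. For small $\delta\leq\delta_2/14$ we obtain $S_h\ll t^{2/3-\delta}$ in both cases, as required.
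\end{proof}

\section{The Gaussian moments}\label{sec:moments}

\subsection{Large values and local mass}
Call two arcs $I,J$ of the unit circle a \emph{pair of size $s$} if their lengths, and the distance from $I$ to $J\cup(-J)$, are all $\asymp s$. Let $\Box$ be an $r\times r/s$ rectangle whose long side points towards $I$, and let $\Box^*$ be the dual rectangle. Any translate of $\pm J+\Box^*$ meets $I+\Box^*$ in a set of area $O(|\Box^*|)$. By Plancherel and Cauchy--Schwarz, if the Fourier transform of $V$ is supported in $(I+\Box^*)\times(\pm J+\Box^*)$, then
\begin{equation}\label{eq:bil}
\int_{\R^2}|V(x,x)|^2\dd x\ll\frac1{|\Box|}\iint|V(x,y)|^2\dd x\dd y .
\end{equation}
The set $\{(\xi,\xi'):\xi'\neq\pm\xi\}$ has a Whitney decomposition into dyadic squares $I\times J$ formed by such pairs. The sets $I-J$ have bounded overlap, because $(\xi,\xi')\mapsto\xi-\xi'$ is at most two-to-one off the diagonal.

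Fix a weight $\omega\asymp(1+|x|)^{-100}$ of integral $1$ with $\widehat\omega$ compactly supported, and put $\omega_r(x)=r^{-2}\omega(x/r)$.

\begin{lemma}\label{lem:euc}
Let $u$ be a bounded real solution of $\Delta u+u=0$ on $\R^2$. For $A\geq1$, $r$ large in terms of $\eps$, and $N\geq r^2$, we have
\[
\int_{u^2>Ar^{1+\eps}}u^4\,\omega_N\ll r^{2\eps}\int(u^2*\omega_r-A)_+^2\,\omega_N .
\]
\end{lemma}

\begin{proof}
Use a smooth partition of unity to write $u=\sum u_\tau$, over arcs $\tau$ of length $\asymp1/r$. Put $u_I=\sum_{\tau\subset I}u_\tau$. Then $\sum|u_\tau|^2\ll u^2*\omega_r$. By local orthogonality, for any partition into arcs $I$,
\begin{equation}\label{eq:bessel}
\sum_I|u_I|^2*\omega_r\ll u^2*\omega_r .
\end{equation}
We use the broad--narrow decomposition of \cite{BG}. If a short arc is cut into $K$ equal parts, then its function is bounded by $3\max|u_I|+K\max|u_Iu_J|^{1/2}$, where the second maximum is over non-adjacent parts. Iterating with $K$ large in terms of $\eps$, we get
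\[
|u|\leq r^{\eps/4}\max|u_Iu_J|^{1/2}.
\]
Here $(I,J)$ runs over pairs of $O(\log r)$ sizes $s\gg 1/r$, and over the terms $(\tau,\tau)$. Each arc occurs $O(1)$ times.

Let $G_I$ be the average of $|u_I|^2$ against the weight $\omega$ adapted to an $r\times r/s$ box. Bernstein's inequality gives $|u_I|^2\ll rs\,G_I$. By \eqref{eq:bil}, the mean of $|u_Iu_J|^2$ on such a box is $O(G_IG_J)$. For the terms $(\tau,\tau)$ this follows from Bernstein's inequality. If $|u_Iu_J|>Ar^{1+\eps/2}$ somewhere in the box, then $\max(G_I,G_J)\gg Ar^{\eps/2}$ there. Hence, for any fixed $C$, the integral in the lemma is
\[
\ll r^\eps\sum_s\sum_{|I|=s}\int(G_I-CA)_+^2\,\omega_N .
\]
Now $G_I$ is bounded by a multiple of an average of translates of $|u_I|^2*\omega_r$. We conclude by Jensen's inequality, the inequality $\sum(a_I-A)_+^2\leq(\sum a_I-A)_+^2$ for $a_I\geq0$, and \eqref{eq:bessel}.
\end{proof}

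In polar coordinates, $f(g\cdot x)=\sum_nf_n(g)\Phi_n(|x|)e^{-in\arg x}$, where the $\Phi_n$ are normalized Legendre functions. For $1\leq r\leq t^{1/2}$ and $|n|\leq r/2$, the Liouville--Green approximation shows that $|\Phi_n|^2$ has mean $\asymp1/r$ on $|x|\leq r$. Therefore
\begin{equation}\label{eq:fn}
\sum_{|n|\leq r/2}|f_n|^2\ll r\,\A_r(f^2).
\end{equation}

\begin{lemma}\label{lem:hyp}
For $t^\eps\leq r\leq t^\kappa$ we have $\displaystyle\int_{D\cap\{f^2>rt^\eps\}}f^4\dd\mu\ll t^{O(\eps)}r^{-1}$.
\end{lemma}

\begin{proof}
Write $f(z)=\int P(z,b)^{1/2+it}\dd\nu(b)$, where $P$ is the Poisson kernel and $\nu$ is Helgason's boundary distribution. The Fourier coefficients of $\nu$ with respect to a frame $g$ have modulus $|f_n(g)|\ll(t+|n|)^{O(1)}$. Put $r_1=rt^{-\eps/2}$, and define $f_\tau$ and $f_I$ by a smooth partition of the boundary into arcs of length $\asymp1/r_1$. We repeat the proof of Lemma \ref{lem:euc} with $r_1$ in place of $r$, using boxes aligned with the geodesics that end in the relevant arc. That proof uses two facts.

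The first is the location of the Fourier transform of $f_I$ on a box. In Fermi coordinates $(x,y)$ along the axis of the box, with $\vartheta$ the visual angle of $b$, we have
\[
P^{-1}=\cosh x\cosh y-\sinh x\cosh y\cos\vartheta-\sinh y\sin\vartheta .
\]
Thus $\log P=x\cos\vartheta+y\sin\vartheta+O(y^2+x^2\vartheta^2)$. On the box, $y\ll r_1/t$, $x\ll r_1/(st)$ and $\vartheta\ll s$. So $t$ times the error is $O(r^2/t)=O(t^{-1/10})$, together with its rescaled derivatives. Hence, up to negligible errors, a smooth cutoff of $f_I$ has the same Fourier support as in the Euclidean case, with $\Box^*$ dilated by an arbitrarily small power of $t$.

The second fact is the bound for $\sum|f_\tau|^2$. Up to a negligible error, $f_\tau(g)$ involves only the coefficients with $|n|\leq r/2$. Parseval's identity and \eqref{eq:fn} give $\sum|f_\tau|^2\ll t^{\eps/2}\A_r(f^2)$.

It follows that our integral is $\ll t^{O(\eps)}\int_{D'}(\A_r(f^2)-2)_+^2+t^{-10}$. We finish by Lemma \ref{lem:spec} with $n=0$.
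\end{proof}

\subsection{The distribution of directions}
For a smooth function $\chi$ on the circle, put $f_\chi=\sum_n\widehat\chi(n)i^{-n}f_n$. For cusp forms let $\sigma_g=\mathbf m$. For Eisenstein series let
\[
\sigma_g=\frac{\pi}{6\log t}\sum_{|v|\leq\sqrt t}\frac{\delta_{v/\bar v}+\delta_{-v/\bar v}}{|v|^2}+o(1)\,\mathbf m ,
\]
where the multiple of $\mathbf m$ is chosen to make the total mass equal to $M_0(g)$. The odd Fourier coefficients of $\sigma_g$ vanish. Counting primitive vectors in sectors gives $\int\xi^{2n}\dd\sigma_g(\xi)=M_n(g)+O(n^{O(1)}t^{-1/3})$ for $n\geq1$. It also shows that $\sigma_g\to\mathbf m$ weakly, uniformly on $D$.

\begin{lemma}\label{lem:dir}
Let $t^\eps\leq N\leq t^{1/100}$, and let $\chi\ll1$ be a trigonometric polynomial of degree at most $K$, where $1\leq K\leq N^{1/10}$. Then
\begin{equation}\label{eq:dir}
\Big\|\A_N|f_\chi|^2-\int|\chi|^2\dd\sigma_g\Big\|_{L^2(D)}\ll K^{O(1)}t^\eps\big(N^{-1/2}+t^{-\delta_0}\big).
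\end{equation}
Moreover, for $0<s\leq1$,
\begin{equation}\label{eq:pairs}
\int_D(|\sigma_g|\times|\sigma_g|)\{|\xi-\xi'|\asymp s\}\dd g\ll s .
\end{equation}
\end{lemma}

\begin{proof}
We have $\mathsf R(f_mf_n)=c_mf_{m+1}f_n+c_nf_mf_{n+1}$. Integration by parts, \eqref{eq:fn} and Lemma \ref{lem:spec} show that $\A_N(f_{m+1}f_n+f_mf_{n+1})$ is $O(K^{O(1)}/N)$ in $L^2(D)$ for $m,n\ll K$. Up to this error, $\A_N(i^{n-m}f_m\overline{f_n})$ therefore equals $\A_N(f_{(m-n)/2}^2)$ if $m-n$ is even, and $0$ if $m-n$ is odd. Now \eqref{eq:dir} follows from Lemma \ref{lem:spec}.

In \eqref{eq:pairs} only pairs of atoms need attention. They come from vectors $v,v'$, say with $|v|\leq|v'|$, whose angle is at distance $\asymp s$ from $0$ or from $\pi/2$. In the first case $|v'|^2\gg1/s$, since $|v\wedge v'|\geq1$. For given $v$, the number of such $v'$ with $|v'|\asymp V$ is then $\ll1+sV^2\ll sV^2$. So these pairs contribute $O(s)$. In the second case the base point of $g$ lies within $O(s)$ of the geodesic joining the two cusps given by $v$ and $v'$. This happens on a subset of $D$ of measure $O(s)$, so these pairs also contribute $O(s)$.
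\end{proof}

\subsection{Proof of Theorem \ref{thm:Lp}}
We approximate $f$ near $g$ by the exact Helmholtz solution
\[
u(x)=\sum_{|n|\leq t^{1/10}}f_n(g)J_n(|x|)e^{-in\arg x}.
\]
Let $u_\chi$ be its image under the Fourier multiplier $\chi$. The Poisson integral gives $\Phi_n(|x|)=J_n(|x|)+O((1+n^2+|x|^2)/t)$. Together with \eqref{eq:fn} and Lemma \ref{lem:sup}, this gives $f_\chi(g\cdot x)=u_\chi(x)+O(t^{-1/5})$ for $|x|\leq t^{1/11}$ and all $\chi$ used below. Let $\|\cdot\|$ be the $L^2$ norm for the measure $\omega_{N_1}(x)\dd x\dd g$, where $g\in D$ and $N_1=t^{1/50}$. The range $|x|>t^{1/11}$ is negligible for this measure.

Let $r_0=t^\eta$, with $\eta>0$ a small constant, and let $r\leq r_0^{1/2}$ be large. By a smooth cutoff at frequency $1/r_0$, write $u^2*\omega_r=e^\flat+e^\sharp$. The low part satisfies $e^\flat\ll u^2*\omega_{r_0}$. So Lemma \ref{lem:spec} gives $\|(e^\flat-C)_+\|^2\ll t^\eps/r_0\ll1/r$ for some constant $C$.

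In the high part only Whitney pairs of size $1/r_0\ll s\ll1/r$ occur. We define $u_I$ as before, from a smooth partition into arcs of length a small multiple of $1/r_0$. By bounded overlap,
\[
\|e^\sharp\|^2\ll\sum_{(I,J)}\|u_Iu_J\|^2 .
\]
We apply \eqref{eq:bil} on $N\times N/s$ boxes with $N=t^{1/100}$. The means of $|u_I|^2$ and $|u_J|^2$ on these boxes are given by \eqref{eq:dir} with $K=r_0^2$. The error there is $O(r_0^{-3})$ if $\eta$ is small enough. By \eqref{eq:pairs}, the pairs of size $s$ contribute $O(s)$, so
\begin{equation}\label{eq:high}
\|e^\sharp\|^2\ll1/r .
\end{equation}
Lemma \ref{lem:euc} now gives
\[
\int_{D\cap\{f^2>2Cr^{1+\eps}\}}f^4\dd\mu\ll r^{-1+O(\eps)}
\]
for large $r\leq t^{\eta/2}$. By Lemma \ref{lem:hyp}, the same bound holds for $t^{\eta/2}\leq r\leq t^\kappa$. Hence, for all large $\alpha$,
\[
\int_{D\cap\{|f|>\alpha\}}f^4\dd\mu\ll\alpha^{-2+\eps}+t^{-\kappa+\eps}.
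\]
By Lemma \ref{lem:sup}, the set is empty unless $\alpha\ll t^{\kappa-\delta_1}$. In that range the right side is $O(\alpha^{-1-\delta_1})$. A dyadic summation gives $\|f\|_{L^p(D)}\ll1$ for $p<5+\delta_1$. \qed

\subsection{Proof of Theorems \ref{thm:Eis} and \ref{thm:cusp}}
We may assume that $\psi$ is a probability density. Choose a random frame $g$ with this density. By elliptic regularity, the random functions $x\mapsto f(g\cdot x)$ are tight in $C^\infty(\R^2)$. Every limit $u^\infty$ is a stationary solution of the Helmholtz equation.

Fix a trigonometric polynomial $\chi$. The proof of \eqref{eq:high} applies equally to $|u_\chi|^2*\omega_r$. By \eqref{eq:dir} with $N=r_0^{1/2}$, the low part of this function tends to $\int|\chi|^2\dd\mathbf m$ in $L^2$. Hence
\[
\E\Big|\,|u^\infty_\chi|^2*\omega_r-\int|\chi|^2\dd\mathbf m\Big|^2\ll_\chi\frac1r .
\]
Letting $r\to\infty$, we see that almost every ergodic component of $u^\infty$ has spectral measure $\mathbf m$. By Theorem \ref{thm:rigid}, $u^\infty(0)$ is a standard Gaussian variable. So $f(g)$ converges in law to a standard Gaussian variable. By Theorem \ref{thm:Lp}, $\Phi(f(g))$ is uniformly integrable when $5+\delta<p$. \qed

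\section{Preliminaries on ergodic waves}\label{sec:prelim}

A \emph{system} is an ergodic measure preserving action $(T_x)$ of $\R^2$ on a standard probability space $\Omega$. Let $H=H(\Omega)\subset L^2(\Omega)$ consist of the functions whose spectral measure is absolutely continuous with respect to $\mathbf m$. Let $P$ be the orthogonal projection onto $H$. For an arc $I$, we now write $h_I$ for the spectral projection of $h\in H$.

Extensions are always ergodic. Two extensions of a system have a common extension, namely an ergodic component of their relative product. On a self-joining, $h$ and $h'$ denote the pullbacks of $h$ under the two coordinates. The \emph{overlap} of the joining is the contraction $U$ of $H$ defined by $\langle Uh,k\rangle=\E[h'\bar k]$.

\subsection{A Hilbert--Schmidt bound}

\begin{lemma}\label{lem:HS}
For any system and any finite sum $Q=\sum h_i\bar k_i$ with $h_i,k_i\in H$, we have
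\[
\|Q-\E Q\|_2\ll\Big\|\sum h_i\otimes\bar k_i\Big\|
\]
with an absolute constant. In particular, $\|h\|_4\ll\|h\|_2$ on $H$, and $\|P\Psi P\|_{\mathrm{HS}}\ll\|\Psi\|_2$ for bounded $\Psi$ of mean zero.
\end{lemma}

\begin{proof}
For a Whitney pair put $Q_{IJ}=\sum_ih_{i,I}\overline{k_{i,J}}$. Apply \eqref{eq:bil} to
\[
V(x,y)=w(x)w(y)\sum_i(h_{i,I}\circ T_x)\,\overline{(k_{i,J}\circ T_y)},
\]
where $w$ is adapted to $\Box$ and $\widehat w$ is supported in $\Box^*$. Let $r\to\infty$, and apply the ergodic theorem, on the left to truncations of $|Q_{IJ}|^2$. We get $\|Q_{IJ}\|_2\ll\|\sum h_{i,I}\otimes\overline{k_{i,J}}\|$. By bounded overlap, the sum of the $Q_{IJ}$ of size $\geq1/K$ obeys the required bound, uniformly in $K$.

Let $\Psi$ be bounded, with spectrum avoiding a neighbourhood of $0$. Every bounded function of mean zero is a bounded $L^2$ limit of such functions. By duality, it suffices to show that the remaining terms of $Q$ pair with $\Psi$ to $o(1)$ as $K\to\infty$. The terms near the diagonal have spectrum within $O(1/K)$ of $0$, so they pair to zero.

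The terms near the antidiagonal form boundedly many sums $\sum_\tau h_\tau\overline{k_{\tau'}}$, where $|\tau|\asymp1/K$ and $\tau'$ is within $O(1/K)$ of $-\tau$. Their spectra lie in boundedly overlapping discs of radius $O(1/K)$. The smooth projections $\Psi_\tau$ of $\Psi$ to these discs satisfy $\sum|\Psi_\tau|^2\ll\|\Psi\|_\infty^2$ pointwise. So the pairing is $\ll\|\Psi\|_\infty\|\max_\tau|h_\tau|\|_2\|k\|_2$.

Finally, $\|\max_\tau|h_\tau|\|_2\to0$. Indeed, by absolute continuity we may replace the sharp cutoffs by smooth ones supported in $\tau$, with an arbitrarily small error in $L^2(\ell^2)$. Then $|h_\tau|^2\ll|h_I|^2*\omega_K$, where $I\supset\tau$ belongs to any fixed dyadic partition. The right side tends to $\|h_I\|_2^2$ in $L^1$, and this is uniformly small for a fine partition.
\end{proof}

\subsection{An extremal field}

\begin{proposition}\label{prop:Lie}
Suppose that Theorem \ref{thm:rigid} is false. Then there is a system generated by $H\neq0$, and a Lie group $C$ of its automorphisms whose centre contains the translations, with the following property. If the overlaps $U_n$ of a sequence of ergodic self-joinings tend weakly to $1$, then $U_n\in C$ for large $n$, and $U_n\to1$ in $C$.
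\end{proposition}

\begin{proof}
\emph{Step 1: a maximizer.} Consider the real $h\in H(\Omega)$ with spectral measure $\leq\mathbf m$, on all systems $\Omega$. By approximation and scaling, one of them is not a Gaussian variable. So there are $a\in\R$, $c\in\CC$ and $\eps_0>0$ such that the functional
\[
J(h)=\E\,\Theta(h,\|h\|_2^2),\qquad\Theta(u,v)=\Re\big(c(e^{iau+a^2v/2}-1)\big)-\eps_0v,
\]
has a positive supremum on this class.

The laws of the fields $x\mapsto h\circ T_x$ are tight in $C^\infty(\R^2)$. By Lemma \ref{lem:HS} their fourth moments are bounded. By the same lemma, the mean of $(h\circ T_x)(h\circ T_{x+y})$ against $\omega_R(x)$ has variance $O(1/R)$. Hence almost every ergodic component of a limit law has the limiting covariance. Applying this to a maximizing sequence, we see that the supremum is attained, by some $h\neq0$. A \emph{copy} is an element of some $H(\Omega)$ whose field has the same law as that of $h$.

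\emph{Step 2: the second variation.} Let $k,k',k''$ be copies on one system, with $k'$ and $k''$ within $4\eta$ of $k$ in $L^2$. Put $v=k''-k'$. The segment from $k'$ to $k''$ lies in our class, and $J$ is maximal at both ends. So the second derivative of $J$ along it is nonnegative at some point $l$.

We have $\Theta_{uu}+2\Theta_v=-2\eps_0$. Also $|\langle l,v\rangle|\leq\|v\|_2^2$, since $\|k'\|_2=\|k''\|_2$. Put $\Psi_l=\Theta_{uu}(l,\|l\|_2^2)-\E\,\Theta_{uu}(l,\|l\|_2^2)$. Then the second derivative is
\[
\E[\Psi_lv^2]-2\eps_0\|v\|_2^2+O(\|v\|_2^3).
\]
Replacing $\Psi_l$ by $\Psi_k$ costs $O(\eta\|v\|_4^2)$. So, for a small fixed $\eta<\|h\|_2$,
\begin{equation}\label{eq:second}
\eps_0\|v\|_2^2\leq\langle P\Psi_kPv,v\rangle .
\end{equation}
Since $P\Psi_kP$ is compact, the copies within $4\eta$ of $k$ on any one system form a compact set.

\emph{Step 3: saturation.} The norm $\|P\Psi_kP\|_{\mathrm{HS}}$ increases under extensions and is bounded. By taking an inverse limit, we find an extension $\Omega'$ beyond which it cannot increase. On every further extension, $P\Psi_kP$ then vanishes on the orthogonal complement of $H(\Omega')$.

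Let $k'$ be a copy within $4\eta$ of $k$ on such a further extension. Let $k''$ be a second version of $k'$, conditionally independent over $\Omega'$. On almost every ergodic component of the relative product, $k''-k'$ is orthogonal to $H(\Omega')$. So $k'=k''$ by \eqref{eq:second}, which means that $k'$ is defined on $\Omega'$.

We do this for a countable dense set of copies $k$, and repeat countably often. In the resulting system, let $\mathcal X$ be the set of copies that can be joined to $h$ by a chain of copies with steps $\leq\eta$. No extension enlarges $\mathcal X$. The set $\mathcal X$ is translation invariant, and we let $\Omega_0$ be the factor it generates. By passing to a common extension, we see that no extension of $\Omega_0$ enlarges $\mathcal X$ either.

\emph{Step 4: the group.} Let $C_0$ be the group of automorphisms of $\Omega_0$ that commute with the translations and preserve $\mathcal X$. On an ergodic self-joining with $\|h-h'\|_2\leq\eta$, the two versions of $\mathcal X$ coincide. So this joining is the graph of an element of $C_0$.

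The set $\{c\in C_0:\|ch-h\|_2\leq\eta\}$ moves each point of $\mathcal X$ within a compact set, by Step 2 applied along a chain. So it is compact, and $C_0$ is locally compact. By the Gleason--Yamabe theorem \cite[Theorem 1.1.13]{Tao}, there are an open subgroup $C_1$ and a compact normal subgroup $K$ of $C_1$ such that $C_1/K$ is a Lie group and $\|ch-h\|_2<\eta/4$ on $K$.

Let $\Omega$ be the factor generated by $H=H(\Omega_0)^K$, and let $C$ be the image of $C_1$ acting on $\Omega$. Since $h$ is within $\eta/4$ of $H$, we have $H\neq0$. Given joinings of $\Omega$ with $U_n\to1$, lift them to ergodic self-joinings of $\Omega_0$. For large $n$ these have $\|h-h'\|_2\leq\eta$, so they are graphs of elements $c_n$ of a compact subset of $C_0$. Any limit $c_\infty$ of a subsequence acts trivially on $H$. Along that subsequence, $c_nc_\infty^{-1}$ induces $U_n$ and tends to $1$ in $C_1$. This proves the proposition.
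\end{proof}

\subsection{Derivations}\label{ss:der}
From now on we fix the system of Proposition \ref{prop:Lie}. Let $\fc$ be the Lie algebra of $C$, and let $\fp\subset\fc$ be the plane of translations. We denote by $z,z^{-1}\in\fp_\CC$ the elements that act on $H$ by the multipliers $\xi_1\pm i\xi_2$. They are central, and every nonzero polynomial in $z$ is injective on $H$.

Call a nonzero ideal $\fn\subset\fc$ \emph{mixing} if the corresponding group has no nonzero finite-dimensional subrepresentation in $(H^{\fn})^\perp$. For example, $\fc$ is mixing. Choose a mixing ideal $\fn$ for which the annihilator $\fb\subset\fc$ of $H^\fn$ has minimal dimension. Put $H_1=H^\fn$ and $H_2=H_1^\perp\neq0$. By minimality,
\begin{equation}\label{eq:min}
H^{\ft}=H_1\quad\text{for every mixing ideal }\ft\subset\fb .
\end{equation}
Let $\Omega_1$ be the factor generated by $H_1$, which may be trivial. For bounded $\Psi$ of mean zero on $\Omega_1$, the compact operator $P\Psi P$ commutes with $\exp\fn$. So it vanishes on $H_2$. Thus
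\begin{equation}\label{eq:cond}
\E[h\bar k\mid\Omega_1]=\langle h,k\rangle\qquad(h,k\in H_2).
\end{equation}

Let $\fa$ be an abelian subalgebra with $\fp\subset\fa\subset\fp+\fb$, and let $(e_j)$ be a basis of it. Let $\fz$ be the centralizer of $\fa$ in $\fb$. Each polynomial $p\in\Sym\fa_\CC$ acts on $H$ as a function of the spectral parameter $\chi\in\fa^*$. We call $p$ a \emph{relation} if it acts as zero. Operator identities are understood on vectors that are smooth for $\fa+\fz$. A linear map $X:\fa\to\fz$ is a \emph{derivation} if, for every $p$,
\[
Xp:=\sum_j(\partial_jp)\,Xe_j\quad\text{vanishes on }\ker p .
\]
A \emph{biderivation} is a bilinear map $\fa\times\fa\to\fz$ which is a derivation in each variable. The next lemma is the step that has no analogue for the parabola.

\begin{lemma}\label{lem:unit}
If a derivation $X$ takes values in $\fa$, then the function $Xz/z$ takes finitely many values almost everywhere.
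\end{lemma}

\begin{proof}
The polynomial $p=z\cdot z^{-1}-1$ is a relation. Hence so are $X^jp$ and $e^{sX}p$. For almost every $\chi$, the exponential polynomials $s\mapsto(e^{sX}z^{\pm1})(\chi)$ therefore have product $1$. So each of them is a constant multiple of a single exponential, whose exponent is an eigenvalue of $X$.
\end{proof}

We call $\fa$ \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(A1)] There is a flag $\fp=\fa_1\subset\dots\subset\fa_m=\fa$ with the following property. For each $i\geq2$ there are relations $\sum_jz^jY_j-q$, with $Y_j\in\fa_{i,\CC}$ and $q\in\Sym\fa_{i-1,\CC}$, whose coefficients $Y_j$ together span $\fa_{i,\CC}/\fa_{i-1,\CC}$.
\item[(A2)] Every biderivation of $\fa$ is zero.
\end{itemize}

\begin{proposition}\label{prop:adm}
There is an admissible $\fa$ all of whose derivations take values in $\fa$.
\end{proposition}

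\begin{proof}
\emph{Step 1: orders.} Say that a polynomial $Y(u)\in\fb_\CC[u]$ has \emph{order} at least $k$ if $Y^{(j)}(z^2)=0$ on $H$ for all $j<k$. A nonzero $Y$ has order less than $\dim\fb$. Indeed, write $Y=\sum p_i(u)Y_i$ with the $p_i$ and the $Y_i$ linearly independent. If the order were larger, the Wronskian of the $p_i$, evaluated at $z^2$, would annihilate each $Y_i$. Let $k$ be the largest order of a nonzero polynomial.

Suppose that $Z(u,u')\in\fb_\CC[u,u']$ has order at least $k_1$ in $u$ and at least $k_2$ in $u'$. Then
\begin{equation}\label{eq:orders}
k_1+k_2>k\quad\Longrightarrow\quad Z=0 .
\end{equation}
To see this, divide a nonzero $Z$ by the largest possible power of $u-u'$, which preserves both orders, and then put $u'=u$.

For a derivation $X$, we have $X(Y^{(j)}(z^2))=(XY)^{(j)}(z^2)+2zY^{(j+1)}(z^2)Xz$. So $X$ lowers orders by at most $1$, and does not lower them if $Xz=0$. We also have
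\begin{equation}\label{eq:plane}
X(z^{-1}u+z)=(1-uz^{-2})Xz .
\end{equation}

\emph{Step 2: a first admissible algebra.} If $k\leq1$, put $\ft=0$. Otherwise let $\ft_\CC$ be the span of the coefficients of all polynomials of order $k$. This space is stable under conjugation, as we see by reversing polynomials. It is an ideal because $z$ is central. It is abelian by \eqref{eq:orders}, applied to $[Y(u),Y'(u')]$. On an eigenspace of $\ft$ with nonzero character, $z$ would satisfy a nonzero polynomial equation. So $\ft$ is mixing if $k\geq2$.

Let $\mathcal B$ be the algebra of operators generated by $z^{\pm1}$ and $\ft$, and put $\fa=\fp+(\fb\cap\mathcal B)$. Then (A1) holds for the flag $\fp\subset\fp+\ft\subset\fa$. Let $\beta$ be a biderivation. It is determined by its values on $z$ and $\ft$. Below, $Y$ and $Y'$ denote polynomials of order $k$.

If $k\leq1$, then $\beta(z^{-1}u+z,z^{-1}u+z)=(1-uz^{-2})^2\beta(z,z)$ has order at least $2$. So $\beta=0$.

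If $k\geq3$, then $\beta(Y(u),Y'(u'))=0$ by \eqref{eq:orders}, since $2k-2>k$. It remains to show that a derivation $X$ which vanishes on $\ft$ also has $Xz=0$. By \eqref{eq:min}, almost every $\chi$ in the spectrum of $H_2$ is nonzero on $\ft$. So there are $Y$ and $j\geq1$ such that $Y^{(j-1)}(z^2)=0\neq Y^{(j)}(z^2)$ at $\chi$. Applying $X$ to $p=Y^{(j-1)}(z^2)$ shows that $Xz=0$ on $H_2$. It vanishes on $H_1$ because it lies in $\fb_\CC$.

If $k=2$, then \eqref{eq:plane} shows that $(1-uz^{-2})^2\beta(z,z)$ and $(1-uz^{-2})\beta(z,Y(u))$ lie in $\fb_\CC[u]$ and have order at least $2$. So their coefficients lie in $\ft_\CC$. Hence, for $e\in\fp$, the derivation $\beta(e,\cdot)$ maps $z$ and $\ft$ into $\mathcal B$, and so it maps $\fa$ into $\fa$. By Lemma \ref{lem:unit}, both $\beta(z,z)/z$ and $\beta(z^{-1},z)/z=-z^{-2}\beta(z,z)/z$ take finitely many values. This forces $\beta(z,z)=0$. Then $(1-uz^{-2})\beta(z,Y(u))$ has order at least $3$, so $\beta(z,\ft)=0$. Similarly $\beta(\ft,z)=0$. Now $\beta(Y(u),Y'(u'))$ has order at least $2$ in each variable, so it vanishes. This proves (A2) in all cases.

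\emph{Step 3: enlargement.} Take an admissible $\fa$ of maximal dimension, and let $X$ be a derivation. It suffices to show that $\fa'=\fa+X\fa$ is admissible. It is abelian, because $[X\cdot,X\cdot]$ is a biderivation of $\fa$. For (A1), continue the flag by the spaces $\fa+X\fa_i$, and apply $X$ to $z\cdot z^{-1}-1$ and to the given relations.

If a derivation $X'$ of $\fa'$ vanishes on $\fa$, then $X'X$ is a derivation of $\fa$, as we see by applying $X'$ to $Xp$. Now let $\beta$ be a biderivation of $\fa'$. It vanishes on $\fa\times\fa$. So $\beta(X\cdot,\cdot)$ and $\beta(\cdot,X\cdot)$ are biderivations of $\fa$, and vanish. The same then holds for $\beta(X\cdot,X\cdot)$. This gives (A2).
\end{proof}

\section{Counting the samples of an ergodic wave}\label{sec:rigid}

In this section we derive a contradiction from Propositions \ref{prop:Lie} and \ref{prop:adm}.

\subsection{Initial setup}
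Fix $\fa$ as in Proposition \ref{prop:adm}, with a Euclidean norm, and let $B_R$ be the ball of radius $R$ in $\fa$. The derivations form a Lie algebra. Let $\GG\subset\mathrm{GL}(\fa)$ be the corresponding connected group, and let $|g|$ be the distance from $g$ to $1$ in a left invariant metric. For $g\in\GG$ we have $ga-a\in\fb$ and $\ker p\subset\ker(gp)$.

By Lemma \ref{lem:unit}, there is a nonzero spectral subspace of $H_2$ on which $Xz/z$ is constant for every derivation $X$. Its annihilator in $\fa$ is $\GG$-invariant, and modulo this annihilator $\GG$ acts on $\fp$ by rotations. In this subspace choose nonzero smooth vectors $h_1,h_2$ whose spectral measures on the circle have bounded densities and are carried by two arcs forming a pair.

By Proposition \ref{prop:Lie}, we can complete $h_1,h_2$ to a finite tuple $\hh$ of smooth vectors with the following property. For an overlap $U$ put
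\[
d(U)^2=\|\hh-\hh'\|_2^2=2\Re\langle(1-U)\hh,\hh\rangle .
\]
There is $\eta_0>0$ such that, if the joining is ergodic, and $U$ commutes with $\exp\fa$ and is trivial on $H_1$, then
\begin{equation}\label{eq:simple}
d(U)<\eta_0\quad\Longrightarrow\quad U=\exp Y\ \text{ with }Y\in\fz,\ |Y|\asymp d(U).
\end{equation}

We call $z\cdot z^{-1}-1$ and the relations in (A1) the \emph{basic relations}. For nonzero $\theta\in\fa^*$, let $i$ be minimal with $\theta|_{\fa_i}\neq0$. If $i=1$, let $Z(\theta)$ consist of the two points of the circle at which $\theta|_\fp$ is tangent. Otherwise let $Z(\theta)$ be the set of common zeros of the functions $\sum_jz^j\theta(Y_j)$ from the $i$-th step of (A1). In either case $Z(\theta)$ is finite, and
\begin{equation}\label{eq:nondeg}
z(\chi)\notin Z(\theta)\quad\Longrightarrow\quad\partial_\theta p(\chi)\neq0\ \text{ for some basic relation }p .
\end{equation}
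Fix a finite set $\mathcal P$ of polynomials which contains the basic relations and suffices to define the space of derivations. We may take them real valued on $\fa^*$.

Choose a countable set $\mathcal D\subset H$ of $\fa$-smooth vectors which is stable under the $e_j$ and under projections to dyadic arcs. We require it to contain $\hh$, a dense subset of $H_1$, and a dense subset of $\ker p$ for each $p\in\mathcal P$. We also require it to contain a dense set of vectors with compact spectrum in $\fa^*$ and bounded density on the circle.

We identify a point of $\Omega$ with its \emph{sample} $F=(F_k)_{k\in\mathcal D}\in C^\infty(\fa)^{\mathcal D}$, where $F_k(a)$ is the value of $\exp(a)k$ at that point. The coordinates in $H_1$ determine its image in $\Omega_1$. For $g\in\GG$, the function $F\circ g$ has the same coordinates in $H_1$ as $F$. It also satisfies the same differential equations $p(\partial)F_k=0$, for $p\in\mathcal P$ and $k\in\ker p$.

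By the pointwise ergodic theorem and Egorov's theorem, there is a compact set $\T$ of samples, of measure at least $1/2$, with the following two properties. First, for each ball $B\subset\fa$, the law of $F(a+\cdot)$, with $a$ uniform in $RB$, tends to the law of $\Omega$ as $R\to\infty$, uniformly for $F\in\T$. Second, the means of each $|F_k|^4$ over $RB$ are bounded for $R\geq1$ and tend to $\|k\|_4^4$, again uniformly on $\T$.

\subsection{The drift between two samples}
Let $R_n\to\infty$. Let $F_n$ and $F_n'$ be elements of $\T$ over the same point of $\Omega_1$, each composed with an element of $\GG$ tending to $1$. Along a subsequence, the distribution of $(a,F_n(R_na+\cdot),F'_n(R_na+\cdot))$ converges to a measure $\dd a\otimes\lambda_a$. Here $\lambda_a$ is an $\fa$-invariant self-joining. Its overlap $U(a)$ commutes with $\exp\fa$ and is trivial on $H_1$.

\begin{lemma}\label{lem:transport}
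For $p\in\mathcal P$ we have, in the sense of distributions,
\begin{equation}\label{eq:transport}
\sum_j(\partial_jp)\frac{\partial U}{\partial a_j}=0\quad\text{on }\ker p .
\end{equation}
For almost every $a$, almost every $\R^2$-ergodic component of $\lambda_a$ has overlap $U(a)$.
\end{lemma}

\begin{proof}
Write $p(\chi)-p(\chi')=(\chi-\chi')\cdot\mathbf J(\chi,\chi')$, so that $\mathbf J(\chi,\chi)=\nabla p(\chi)$. For $k,l\in\mathcal D\cap\ker p$, apply the bilinear differential operator with symbol $\mathbf J$ to $F'_{n,k}$ and $\overline{F_{n,l}}$. The result is a divergence-free vector field. Passing to the limit gives \eqref{eq:transport}.

Now let $k,l\in\mathcal D$ have compact spectrum and bounded density. For dyadic arcs $I$ of length $s$, put $W_I=F'_{n,k_I}\overline{F_{n,l_I}}$. For large $n$, the spectrum of $W_I$ lies in the closed cone $\Gamma_I$ generated by the differences $\chi-\chi'$. Here $\chi,\chi'$ lie in a fixed compact set, satisfy the basic relations, and have $z$-values in $2I$.

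Suppose that arcs $I$ shrink to a point $z_0$, and unit vectors in $\Gamma_I$ tend to $\theta$. Subtracting the basic relations at $\chi$ and $\chi'$, we find that $z_0\in Z(\theta)$. Let $\eps>0$. By compactness, if $s$ is small enough, each unit vector is within $s$ of at most $\eps/s$ of the cones $\Gamma_I$.

By Lemma \ref{lem:HS}, each $W_I$ has mean square $O(s^2)$ at the scale $R_n$. Multiply $W=\sum W_I$ by a positive weight at this scale with compactly supported Fourier transform. If $A$ is large in terms of $s$, the part of the product with frequencies $\geq A/R_n$ has mean square
\[
\ll\frac{\eps}{s}\sum_Is^2\ll\eps .
\]
The other part is equicontinuous at the scale $R_n$. Hence the variance of $\sum_Ik'_I\overline{l_I}$ under $\lambda_a$ is $O(\eps)$ on average over any fixed ball. On each ergodic component this function has the same mean as $k'\bar l$. Since $\eps$ is arbitrary, the second assertion follows.
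\end{proof}

Call a map $U_0(a)=c\exp(Xa)$ \emph{exact} if $X$ is a derivation and $c$ lies in the group generated by $\exp\fz$. Exact maps satisfy \eqref{eq:transport}.

\begin{lemma}\label{lem:affine}
There is $\eta_1>0$ with the following property. If the root mean square of $d(U(a))$ on $B_1$ is at most $\eta\leq\eta_1$, then $U(a)=\exp(Y)\exp(Xa)$ for almost all $a\in\fa$. Here $Y\in\fz$, $X$ is a derivation, and $|Y|+|X|\ll\eta$.
\end{lemma}

\begin{proof}
We use only \eqref{eq:transport} and the fact that each $U(a)$ is an overlap to which \eqref{eq:simple} applies. These properties are preserved by translations and dilations of $a$, and by multiplication by exact maps. For a ball $B$, let $e(B)$ be the infimum, over exact $U_0$, of the root mean square of $d(U_0^{-1}U)$ on $B$. We claim that
\begin{equation}\label{eq:decay}
e(\tfrac12B)\leq\tfrac18e(B)\quad\text{whenever $e(B)$ is small enough.}
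\end{equation}

To prove this, consider maps $U_n$ for which $d_n=d(U_n)$ has norm $\eps_n\to0$ in $L^2(B_1)$. Then $V_n=(U_n-1)\hh/\eps_n$ is bounded in $L^2$ and satisfies \eqref{eq:transport} for the basic relations. By velocity averaging \cite{GLPS}, $\langle V_n,\hh\rangle$ is precompact in $L^2(B_{1/2})$. Indeed, multiply by a cutoff and take the Fourier transform in $a$. At a large frequency $\theta$, the equation makes the transform small except where all $|\partial_\theta p(\chi)|/|\theta|$ are small or $\chi$ is large. By \eqref{eq:nondeg}, this set has uniformly small spectral measure for $\hh$.

Now $d_n^2/\eps_n=-2\Re\langle V_n,\hh\rangle$ tends to $0$ in $L^1$. By precompactness, $\int_{B_{1/2}}d_n^4=o(\eps_n^2)$. So the set where $d_n\geq\eta_0$ has measure $o(\eps_n^2)$. Off this set, $U_n=\exp Y_n$ with $|Y_n|\asymp d_n$. It follows that, along a subsequence, $Y_n/\eps_n$ converges in $L^2(B_{1/2})$ to some $Y(a)\in\fz$. It also follows that $(U_n-1)k/\eps_n\to Yk$ for every smooth $k$.

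Thus $Y$ satisfies \eqref{eq:transport}. After mollifying, its first derivatives are derivations and its second derivatives are biderivations. By (A2), $Y(a)=Y_0+Xa$ for a derivation $X$. The exact map $\exp(\eps_nY_0)\exp(\eps_nXa)$ is then at distance $o(\eps_n)$ from $U_n$ on $B_{1/2}$. This proves \eqref{eq:decay}.

Iterating, the ball of radius $\rho\leq1/2$ about any $a\in B_{1/2}$ has $e\ll\eta\rho^3$. By \eqref{eq:simple}, two exact maps at small mean distance $\eps$ on such a ball have values within $O(\eps)$ there, and linear parts within $O(\eps/\rho)$. So the approximating maps converge, as $\rho\to0$, to an exact map $U_a$. The parameters of $U_a$ and $U_{a'}$ differ by $O(|a-a'|^2)$. Hence $U_a$ does not depend on $a$, and $U$ is exact on $B_{1/2}$, with parameters $O(\eta)$.

After dividing by this exact map, we may assume that $U=1$ on a ball. At a boundary point with conormal $\theta$, \eqref{eq:nondeg} shows that, for almost every $\chi$, the fibre of $U$ is constant in some direction transversal to the boundary. So the mean of $d(U)^2$ on small balls about this point tends to $0$. By what we have proved, $U$ is exact near the point, and hence equals $1$ there. Thus there is no largest ball on which $U=1$.
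\end{proof}

\subsection{An upper bound for the number of samples}
Let $d_R(F,F')$ be the root mean square of $|F_\hh-F'_\hh|$ on $B_R$.

\begin{lemma}\label{lem:count}
Let $\eps,\gamma>0$ and $0<\eta\leq\eta_1$. For arbitrarily large $R$, each fibre of $\T$ over $\Omega_1$ is covered by at most $R^\eps$ cells of the form
\[
\{F:\ d_R(F\circ g,F_0)\leq\eta\ \text{ for some $g\in\GG$ with }|g|\leq\gamma\}.
\]
\end{lemma}

\begin{proof}
Consider functions of the form $F\circ g$, with $F$ in one fibre of $\T$ and $|g|\leq\gamma$. We claim that there is a constant $M$, independent of $\eta$ and of $\lambda\geq2$, for which the following holds when $\gamma$ is small and $R$ is large in terms of $\eta$ and $\lambda$. If $F^0,\dots,F^M$ are such functions and $d_R(F^i,F^0)\leq\eta$ for all $i$, then there are $1\leq i<j\leq M$ and a derivation $X$, with $|X|\ll1$, such that
\begin{equation}\label{eq:related}
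d_{\lambda R}(F^i\circ e^{X/R},F^j)\leq\eta,\qquad d_{\lambda R}(F^j\circ e^{-X/R},F^i)\leq\eta .
\end{equation}

Otherwise, take a joint limit of counterexamples with $R\to\infty$ and $\gamma\to0$. By Lemma \ref{lem:affine}, the overlap of $F^i$ with $F^0$ is $\exp(Y_i)\exp(X_ia)$ on all of $\fa$, with $|Y_i|+|X_i|\ll\eta$. If $M$ is large, there are $i<j$ with $\|(\exp Y_i-\exp Y_j)\hh\|_2\leq\eta/2$. Composing $F^i$ with $e^{X/R}$ multiplies its overlap by $\exp(Xa)$. So for $X=X_j-X_i$, both distances in \eqref{eq:related} have limit at most $\eta/2$. This proves the claim.

Take $\lambda$ with $M\leq\lambda^{\eps/2}$, decrease $\gamma$ if necessary, and take $R_0$ large. At the scale $R_0$, compactness gives a cover of each fibre by a bounded number of cells with $g=1$. Inside a cell at the scale $R$, choose a maximal set of the functions $F\circ g$, no two of which satisfy \eqref{eq:related}. This gives at most $M$ cells at the scale $\lambda R$. In the process $|g|$ grows by $O(1/R)$, so it stays below $\gamma$. At the scale $R=\lambda^jR_0$ we have $O(M^j)$ cells, which is at most $R^\eps$ for large $j$.
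\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
Let $\nu$ be the law of two samples $(F,F')$ which are conditionally independent over $\Omega_1$. Identify $\fp$ with $\CC$. Let $\mathcal E_\rho$ be the event that, for some angle $\vartheta$,
\[
\frac1{\pi\rho^2}\int_{x\in\fp,\ |x|\leq\rho}\ \sum_{l=1,2}|F_{h_l}(e^{i\vartheta}x)-F'_{h_l}(x)|^2\dd x\leq\eta .
\]
The next two propositions contradict each other. This proves Theorem \ref{thm:rigid}.

\begin{proposition}\label{prop:lower}
If $\eta$ is small enough, then $\nu(\mathcal E_\rho)\gg\rho^{-1/10}$ for arbitrarily large $\rho$.
\end{proposition}

\begin{proposition}\label{prop:upper}
If $\eta$ is small enough, then $\nu(\mathcal E_\rho)\ll\rho^{-1/6}$ for all large $\rho$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Put $\eps=1/20$, and fix an integer $\ell$ much larger than $\eps^{-1}(1+\dim\GG)$. Take $\gamma$ small, and take $R$ from Lemma \ref{lem:count}. For $i\leq\ell$, let $\M_i(F,F')$ be the set of $g\in\GG$ with
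\[
|g|\leq10^i\gamma,\qquad\frac1{|B_R|}\int_{B_{R/10^i}}|F_\hh\circ g-F'_\hh|^2\leq(10^i\eta)^2 .
\]
These sets increase with $i$, and
\begin{equation}\label{eq:compose}
\begin{split}
\M_i(F,F')\,\M_i(F',F')&\subset\M_{i+1}(F,F'),\\
\M_i(F,F')^{-1}\M_i(F,F')&\subset\M_{i+1}(F',F').
\end{split}
\end{equation}
Let $S_i(F')$ be the left Haar measure of $\M_i(F',F')$. The bounds for the derivatives of samples in $\T$ give $R^{-\dim\GG}\ll S_i\ll1$ there. By the pigeonhole principle, there are an index $1\leq i\leq\ell-3$, a number $S$, and a set $\T'\subset\T$ on which
\[
S\leq S_i\leq S_{i+3}\leq R^\eps S .
\]
The measure of $\T'$ is bounded below independently of $\eta$ and of large $R$.

Put $\rho=R/10^{i+2}$. Let $\T''$ consist of those $F'\in\T'$ for which $F'(a+\cdot)\in\T'$ for a proportion at least $c$ of the $a\in B_\rho$. Averaging over translates by $B_{\rho/2}$ shows that $\T'\setminus\T''$ has measure $O(c)$. We fix $c$, independent of $\eta$, so that $\T''$ has at least half the measure of $\T'$.

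By Lemma \ref{lem:count} and Cauchy--Schwarz, with probability $\gg R^{-\eps}$ both $F$ and $F'$ lie in $\T''$ and in the same cell. Then $\M_1(F,F')$ is not empty. By \eqref{eq:compose}, $\M_{i+1}(F,F')$ then has Haar measure at least $S$.

For $a\in\fa$, the map
\[
(F,F',g)\longmapsto\big(F(ga+\cdot),\,F'(a+\cdot),\,g\big)
\]
preserves the product of $\nu$ and Haar measure, because $ga-a\in\fb$. Apply it to a pair as above, with $g\in\M_{i+1}(F,F')$ and $a\in B_\rho$. The element $g$ lies in the set $\M_{i+2}$ of the new pair. Recall that $g$ acts on the planar restrictions of $F_{h_1}$ and $F_{h_2}$ as a rotation. So, by Fubini's theorem and Markov's inequality, the new pair lies in $\mathcal E_\rho$ for all but a proportion $O(\eta)$ of the $a$. Its second member lies in $\T'$ for a proportion at least $c$.

Take $\eta$ small in terms of $c$, and average over $a$. We find that the triples with $(F,F')\in\mathcal E_\rho$, $F'\in\T'$ and $g\in\M_{i+2}(F,F')$ have measure $\gg SR^{-\eps}$. By \eqref{eq:compose}, each pair accounts for a set of $g$ of measure at most $S_{i+3}(F')\leq R^\eps S$. Hence $\nu(\mathcal E_\rho)\gg R^{-2\eps}$.
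\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $w>0$ be a Schwartz function on $\fp$ with compactly supported Fourier transform. Let $w'\geq0$ be a bump function supported in $|x|\leq1/2$. For $l=1,2$ put $v_l(x)=w(x/\rho)F_{h_l}(x)$, $v'_l(x)=w'(x/\rho)F'_{h_l}(x)$, and
\[
Q_l(\vartheta,b)=\rho^{-2}\int_\fp v_l(e^{i\vartheta}x+b)\overline{v'_l(x)}\dd x .
\]
By conditional independence, \eqref{eq:cond} and the bounded spectral density of $h_l$,
\begin{equation}\label{eq:Q2}
\E|Q_l(\vartheta,b)|^2\ll\rho^{-2}\int_{|x|\leq\rho}|\langle h_l\circ T_x,h_l\rangle|^2\dd x\ll\rho^{-1}.
\end{equation}

By Lemma \ref{lem:HS}, the quantities $\|\widehat{v_l}\|_4^4$ and $\|\widehat{v'_l}\|_4^4$ have expectation $O(\rho^5)$. By the same lemma, smooth means of $|F_{h_l}|^2$, $|\nabla F_{h_l}|^2$ and $|F'_{h_l}|^2$ at the scale $\rho$ have variance $O(1/\rho)$. We discard an event of probability $O(\rho^{-1/6})$. We may then assume that these fourth powers are at most $\rho^{5+1/6}$, and that these means are close to their expectations. Plancherel's theorem gives $\|Q_l(\vartheta,\cdot)\|_2^2\ll\rho^{7/6}$ for every $\vartheta$. By \eqref{eq:bil},
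\begin{equation}\label{eq:Q4}
\int_\fp|Q_1(\vartheta,b)Q_2(\vartheta,b)|^2\dd b\ll\rho^{-2}\rho^{7/3}=\rho^{1/3}.
\end{equation}

Now translate both samples by a uniformly random $y\in\fp$ with $|y|\leq\rho/2$. This preserves $\nu$. If the translated pair lies in $\mathcal E_\rho$ and $\eta$ is small, then for some angle $\vartheta_j=j\eta/\rho\in[-\pi,\pi]$, with $j\in\mathbb Z$, we have
\[
|Q_l(\vartheta_j,(1-e^{i\vartheta_j})y)|\gg1\qquad(l=1,2).
\]
By \eqref{eq:Q2}, this has probability $O(1/\rho)$ for each $j$. By \eqref{eq:Q4}, for $j\neq0$ it holds for a proportion $O_\eta(\rho^{1/3}j^{-2})$ of the $y$. We use the first bound for $|j|\leq\sqrt\rho$ and the second for larger $|j|$. This gives
\[
\nu(\mathcal E_\rho)\ll\rho^{-1/6}+\rho^{-1/2}+\rho^{1/3}\sum_{j>\sqrt\rho}j^{-2}\ll\rho^{-1/6}.\qedhere
\]
\end{proof}

\end{document}
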